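\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{The Affine Flow of Convex Curves in Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine curve shortening flow in ${\bf R}^{2k}$ contracts every smooth closed convex curve to a point. In suitable affine coordinates, rescaled by explicit powers of the remaining time, the curve converges smoothly to $(e^{i\theta},\dots,e^{ik\theta})$. We also classify the convex ancient solutions. The proofs are given for a centro-affine flow in ${\bf R}^n$, which is the one dimensional Yamabe flow when $n=2$ and contains the planar affine flow when $n=3$.
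\end{abstract}

\maketitle

\section{Introduction}

The affine flow is the standard way to smooth a plane shape compatibly with affine changes of view \cite{AGLM,ST}. By the work of Sapiro and Tannenbaum \cite{ST} and Andrews \cite{An}, it shrinks every oval to a point, and the limiting shape is an ellipse. Ni and Zhu \cite{NZ1,NZ2} interpreted it as one of two distinguished analogues of the Yamabe flow on the circle, each governed by a sharp inequality for the total curvature. The affine flow makes sense for curves of any codimension. In this paper we extend the convergence theorem to this setting, and we show that the two flows of Ni and Zhu are the first members of one sequence.

Recall that the affine arc-length of a closed curve ${\bf X}(p)$ in ${\bf R}^m$, $p\in S^1={\bf R}/2\pi{\bf Z}$, is
$$
d\sigma=|\det({\bf X}_p,\partial_p^2{\bf X},\dots,\partial_p^m{\bf X})|^{\frac2{m(m+1)}}dp .
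$$
The {\it affine flow} is
\begin{equation}\label{aff}
{\bf X}_t={\bf X}_{\sigma\sigma}.
\end{equation}
The curve is called {\it convex} if it meets every hyperplane in at most $m$ points, counted with multiplicity. Closed convex curves exist only for even $m=2k$; see Schoenberg \cite{Sc}. For $k=1$ they are the ovals of positive curvature. Our main result is the following.

\begin{theorem}\label{thm1}
Let ${\bf X}_0$ be a smooth closed convex curve in ${\bf R}^{2k}$. Then \eqref{aff} has a unique smooth solution with initial value ${\bf X}_0$ on a maximal interval $[0,T)$, where $T<\infty$, and the solution stays convex. There are an invertible affine map $\Phi=(\Phi_1,\dots,\Phi_k):{\bf R}^{2k}\to{\bf C}^k$ and a diffeomorphism $\vartheta$ of $S^1$ such that, as $t\to T$,
$$
(T-t)^{-\frac{3j^2}{2k+2}}\,\Phi_j({\bf X}(p,t))\to e^{ij\vartheta(p)}\quad\mbox{in } C^\infty(S^1),\qquad j=1,\dots,k.
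$$
In particular the curve shrinks to the point $\Phi^{-1}(0)$.
\end{theorem}

For $k=1$ this is the classical theorem. For $k\ge2$ the curve collapses at $k$ different rates, and the planar methods are not available. The equation is a system whose right hand side involves $2k+1$ derivatives of ${\bf X}$, and it does not reduce to a scalar equation for a support function. Even its parabolicity has to be proved.

We derive Theorem \ref{thm1} from a more general statement. Let $n\ge2$ and $\varepsilon=(-1)^{n-1}$. From now on, a {\it curve} is a smooth map ${\bf x}:{\bf R}\to{\bf R}^n$ with ${\bf x}(p+2\pi)=\varepsilon{\bf x}(p)$. It is {\it nondegenerate} if $W=\det({\bf x},{\bf x}_p,\dots,\partial_p^{n-1}{\bf x})$ never vanishes. In that case we define the arc-length and the curvatures $\kappa_2,\dots,\kappa_n$ by
$$
d\sigma=|W|^{\frac2{n(n-1)}}dp,\qquad
\partial_\sigma^n{\bf x}+\kappa_2\partial_\sigma^{n-2}{\bf x}+\dots+\kappa_n{\bf x}=0 .
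$$
The curve is {\it convex} if every nonzero linear function of ${\bf x}$ has at most $n-1$ zeros in $[0,2\pi)$, counted with multiplicity. Convex curves are nondegenerate. We consider the flow
\begin{equation}\label{flow}
{\bf x}_t={\bf x}_{\sigma\sigma}.
\end{equation}

For ${\bf x}=(1,{\bf X})$ this is \eqref{aff}. For $n=2$ and ${\bf x}=\sqrt2\,v^{-1}(\cos\frac p2,\sin\frac p2)$, we have $g=d\sigma\otimes d\sigma=v^{-4}dp\otimes dp$ and $4\kappa_2=k_g:=v^3(4v_{pp}+v)$. Then \eqref{flow} is the one dimensional Yamabe flow $\partial_tg=-k_gg$ of \cite{NZ1}.

The model curve is defined as follows. Let
$$
\Lambda=\{-\tfrac{n-1}2,-\tfrac{n-3}2,\dots,\tfrac{n-1}2\}.
$$
Let $\Gamma(\theta)\in{\bf R}^n$ have the components $\cos\lambda\theta$, $\sin\lambda\theta$ for $0<\lambda\in\Lambda$, together with the component $1$ if $n$ is odd. It is convex, and $\Gamma''=-D\Gamma$, where $D$ is the diagonal matrix with the corresponding entries $\lambda^2$.

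\begin{theorem}\label{thm2}
For every convex initial curve, \eqref{flow} has a unique smooth solution on a maximal interval $[0,T)$, where $T<\infty$, and the solution stays convex. There are $G_0\in GL(n,{\bf R})$ and a diffeomorphism $\vartheta$ of ${\bf R}$, with $\vartheta(p+2\pi)=\vartheta(p)+2\pi$, such that
$$
(T-t)^{-\frac{3}{n+1}D}\,G_0\,{\bf x}(p,t)\to\Gamma(\vartheta(p))\quad\mbox{in }C^\infty\mbox{ as }t\to T.
$$
\end{theorem}

The same estimates classify the ancient solutions.

\begin{theorem}\label{thm3}
Every smooth convex solution of \eqref{flow} defined for all sufficiently negative $t$ has the form
$$
{\bf x}(p,t)=G_0^{-1}(T-t)^{\frac3{n+1}D}\,\Gamma(\vartheta(p)),
$$
with $T\in{\bf R}$ and with $G_0,\vartheta$ as in Theorem \ref{thm2}.
\end{theorem}

As in \cite{NZ1}, the quantity that increases along the flow is the product of the length and the total curvature. It has the following upper bound.

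\begin{proposition}\label{prop1}
Every convex curve satisfies
$$
\int d\sigma\int\kappa_2\,d\sigma\le\frac{n(n^2-1)}6\pi^2,
$$
where the integrals are over one period. Equality holds if and only if the curve is a linear image of $\Gamma$, up to parametrization.
\end{proposition}

For $n=2$, and for $n=3$ with ${\bf x}=(1,{\bf X})$, this gives Theorems 2 and 1 of \cite{NZ1} for smooth functions. Here the inequality is only a tool, and we claim no priority for it. What we need is a local version with a remainder term. The remainder controls all the curvatures, in a norm that is subcritical for the flow.

Let us describe the related work. Theorem \ref{thm2} for $n=2$ is essentially in \cite{NZ2}. Schwartz \cite{Sw} earlier proved convergence for a fourth order flow on the same objects. The planar affine case of Theorem \ref{thm3} is due to Chen \cite{Ch}; for hypersurfaces see Loftin and Tsui \cite{LT}. For the Euclidean flow of space curves with a convex projection, see Sun \cite{Su}. We know of no earlier existence result for \eqref{aff} with $m\ge3$.

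Terng and Wu \cite{TW} studied the flow ${\bf x}_t={\bf x}_{\sigma\sigma}+\frac2n\kappa_2{\bf x}$, which preserves arc-length and belongs to the Gelfand--Dickey hierarchy. It is Hamiltonian, whereas \eqref{flow} is dissipative. From that subject we borrow the Lax formalism and the Miura transformation \cite{KW,QW}. The factorization of disconjugate operators goes back to Frobenius and P\'olya; see \cite{Co}. The use of interpolation inequalities in curve flows follows \cite{DKS}.

Section 2 derives the normalized flow and shows that it is parabolic. Section 3 contains the local inequality. In Section 4 we show that convexity is preserved and bound all derivatives. In Section 5 we identify the steady state and prove Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are proved in Section 6.

\section{The Normalized Flow}

We write $c=\frac4{n(n-1)}$. Both $\partial$ and a prime denote $\partial/\partial\theta$, and a bar denotes the mean over a period.

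Let ${\bf x}$ be a smooth nondegenerate solution of \eqref{flow}. Put
$$
\ell=\frac1{2\pi}\int d\sigma,\qquad d\theta=\ell^{-1}d\sigma,\qquad d\tau=\ell^{-2}dt,\qquad {\bf y}(\theta,\tau)={\bf x}(p,t).
$$
The $\tau$-derivative of $\theta$ at fixed $p$ is a $2\pi$-periodic function $h(\theta,\tau)$. We choose the origin of $\theta$ at each time so that $\bar h=0$, and we put $b=h'$. Then
\begin{equation}\label{y}
{\bf y}_\tau=B{\bf y},\qquad B=\partial^2-h\partial .
\end{equation}
The Wronskian $w=\det({\bf y},\dots,{\bf y}^{(n-1)})$ satisfies $|w|=\ell^{2/c}$. The components of ${\bf y}$ form a basis of the kernel of
$$
L=\partial^n+u_2\partial^{n-2}+\dots+u_n,\qquad u_j=\ell^j\kappa_j .
$$
We set $u_0=1$ and $u_1=u_{n+1}=0$. By the Leibniz rule,
$$
[B,L]-nbL=\Big(2u_2'+\binom n2b'\Big)\partial^{n-1}+\sum_{j=2}^nF_j\,\partial^{n-j},
$$
where
$$
F_j=u_j''+2u_{j+1}'+\sum_{i=0}^{j-1}\binom{n-i}{j-i+1}u_i\,b^{(j-i)}-jbu_j-hu_j' .
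$$
Differentiating $L{\bf y}=0$ in $\tau$, we see that $L_\tau-[B,L]+nbL$ annihilates ${\bf y}$. This operator has order less than $n$, so it vanishes. Hence
\begin{equation}\label{N}
\partial_\tau u_j=F_j\quad(2\le j\le n),\qquad h'=b=-c(u_2-\bar u_2),\qquad\bar h=0 .
\end{equation}
We call \eqref{N} the {\it normalized flow}. From \eqref{y} and $L{\bf y}=0$ we get $w_\tau=(-2u_2-\binom n2b)w=-2\bar u_2w$. Therefore
\begin{equation}\label{ell}
\frac{d}{d\tau}\log\ell=-c\bar u_2,\qquad\frac{d}{dt}\ell^2=-2c\bar u_2 .
\end{equation}
Integrating the equation for $u_2$ gives
\begin{equation}\label{mono}
\frac{d}{d\tau}\bar u_2=\frac c{2\pi}\int_0^{2\pi}(u_2-\bar u_2)^2d\theta\ge0 .
\end{equation}

We give $\partial^ru_j$ the {\it weight} $j+r$. For an integer $s\ge n$, let $U^s=(\partial^{s-j}u_j)_{j=2}^n$ be the vector of derivatives of weight $s$. Let ${\bf H}_s=\prod_{j=2}^nH^{s-j}(S^1)$, with norm $\|\cdot\|_s$. The norm of $L^2(S^1)$ is written $\|\cdot\|$.

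The system \eqref{N} has the form $u_\tau=\mathcal A_0u+N(u)$, where
$$
(\mathcal A_0u)_j=u_j''+2u_{j+1}'-c\binom n{j+1}u_2^{(j)} .
$$
For $s\ge n+1$, the remainder $N$ is a bounded quadratic map from ${\bf H}_s$ to ${\bf H}_{s-1}$. In terms of $U^s$, the linear system $u_\tau=\mathcal A_0u$ reads $U^s_\tau=A\,U^s_{\theta\theta}$, where $A$ is the matrix given by
$$
(AV)_j=V_j+2V_{j+1}-c\binom n{j+1}V_2\quad(2\le j\le n),\qquad V_{n+1}=0 .
$$

\begin{lemma}\label{par}
Every eigenvalue of $A$ has positive real part.
\end{lemma}

\begin{proof}
Suppose $AV=(1+2z)V$ with $V\ne0$. Then $V_{j+1}=zV_j+\binom n{j+1}\binom n2^{-1}V_2$. Thus $V_2\neq0$, and the condition $V_{n+1}=0$ becomes
$$
z\sum_{i=2}^n\binom niz^{n-i}=z\big((1+z)^n-z^n-nz^{n-1}\big)=0 .
$$
Assume that ${\rm Re}\,z\le-\frac12$. Then $\omega=1+1/z$ satisfies $|\omega|\le1$, $\omega\ne1$ and $\omega^n-1=n(\omega-1)$. Hence $1+\omega+\dots+\omega^{n-1}=n$, which is impossible.
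\end{proof}

By Lyapunov's theorem there is a symmetric positive definite matrix $S$ with
\begin{equation}\label{S}
SA+A^TS=2I .
\end{equation}

\begin{proposition}\label{short}
For every nondegenerate initial curve, \eqref{flow} has a unique smooth nondegenerate solution for a short time. The solution continues as long as $\tau$ and $\|u\|_{n+1}$ stay bounded.
\end{proposition}

\begin{proof}
By \eqref{S} and Fourier series, $e^{\tau\mathcal A_0}$ is a strongly continuous semigroup on each ${\bf H}_s$. For $0<\tau\le1$ it maps ${\bf H}_{s-1}$ to ${\bf H}_s$ with norm at most $C\tau^{-1/2}$. The contraction principle, applied to Duhamel's formula, gives a unique solution of \eqref{N} in ${\bf H}_s$ for each $s\ge n+1$. The existence time depends only on $\|u(0)\|_s$. By the usual bootstrap, the solution with smooth data is smooth as long as it exists in ${\bf H}_{n+1}$.

Given $u$, solve the linear parabolic equation \eqref{y} with the given initial curve and the condition ${\bf y}(\theta+2\pi)=\varepsilon{\bf y}(\theta)$. By \eqref{N},
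$$
(L{\bf y})_\tau=([B,L]-nbL){\bf y}+LB{\bf y}=(B-nb)L{\bf y},
$$
so $L{\bf y}$ remains zero. Consequently $w$ is independent of $\theta$, and $w_\tau=-2\bar u_2w$ shows that $w\neq0$. Put $\ell=|w|^{c/2}$ and $dt=\ell^2d\tau$, and let $\theta(p,\tau)$ solve $\theta_\tau=h(\theta,\tau)$. Then ${\bf x}(p,t)={\bf y}(\theta(p,\tau),\tau)$ solves \eqref{flow}. Every solution of \eqref{flow} arises in this way, so it is unique.
\end{proof}

\section{A Local Sharp Inequality}

We call $L$ {\it convex} if it is the operator of a convex curve. This means that all solutions of $Lf=0$ satisfy $f(\theta+2\pi)=\varepsilon f(\theta)$, and that every nontrivial real solution has at most $n-1$ zeros in a period.

Let $\rho\in{\bf R}^n$ have the entries $\rho_i=\frac{n+1}2-i$. The operator of $\Gamma$ is $L_0=\prod_{\lambda\in\Lambda}(\partial-i\lambda)$. We denote its coefficients by $u^0_j$, and we define
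$$
\delta=u_2^0-\bar u_2,\qquad\mbox{where}\quad u_2^0=\frac12\sum_{\lambda\in\Lambda}\lambda^2=\frac{|\rho|^2}2=\frac{n(n^2-1)}{24}.
$$

\begin{proposition}\label{local}
Let $L$ be convex and $a\in{\bf R}$. On $(a,a+2\pi)$ there is a factorization
\begin{equation}\label{fact}
L=(\partial-q_n)\cdots(\partial-q_1)
\end{equation}
with smooth real functions $q=(q_1,\dots,q_n)$ such that
\begin{equation}\label{loc}
\int_a^{a+2\pi}\sin^2\frac{\theta-a}2\,\Big|q-\rho\cot\frac{\theta-a}2\Big|^2d\theta\le4\pi\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $f_i$ be a solution of $Lf=0$ with a zero of order exactly $n-i$ at $a$. Let $W_i$ be the Wronskian of $f_1,\dots,f_i$, and let $W_0=1$. Suppose that $W_i$ vanishes at a point of $(a,a+2\pi)$. Then a nontrivial combination of $f_1,\dots,f_i$ has a zero of order at least $i$ there, and a zero of order at least $n-i$ at $a$. This contradicts convexity.

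So we may put $q_i=(\log|W_i/W_{i-1}|)'$. By induction, $(\partial-q_i)\cdots(\partial-q_1)$ is the monic operator with kernel spanned by $f_1,\dots,f_i$. This proves \eqref{fact}.

Comparing coefficients in \eqref{fact}, we find $\sum q_i=0$ and
$$
u_2=\sum_{i<j}q_iq_j-\sum_i(n-i)q_i'=-\frac12|q|^2-\rho\cdot q' .
$$
For $\varphi\in C_c^\infty(a,a+2\pi)$, an integration by parts gives
$$
\frac12\int|\varphi q-2\varphi'\rho|^2d\theta=\int\big(2|\rho|^2\varphi'^2-u_2\varphi^2\big)d\theta .
$$
Let $\varphi$ tend to $\sin\frac{\theta-a}2$, in $H^1$ and locally in $C^1$. By Fatou's lemma, half of the left side of \eqref{loc} is at most
$$
\int_0^{2\pi}\Big(u_2^0\cos^2\frac{\theta-a}2-u_2\sin^2\frac{\theta-a}2\Big)d\theta .
$$
The same integral with $a+\pi$ in place of $a$ is therefore nonnegative. The two integrals add up to $2\pi\delta$, and \eqref{loc} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
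We have $\int d\sigma\int\kappa_2d\sigma=4\pi^2\bar u_2$, and $\delta\ge0$ by \eqref{loc}. If $\delta=0$, then $q=\rho\cot\frac{\theta-a}2$. This applies to $L_0$ as well, so $L=L_0$ and the curve is a linear image of $\Gamma$. The converse is clear.
\end{proof}

By \eqref{loc}, an upper bound for $\delta$ bounds $q$ in $L^2$ away from the end points. The next lemma converts this into interpolation inequalities for the curvatures.

\begin{lemma}\label{interp}
Let $L$ be convex with $\delta\le\delta_0$, and let $s\ge n$.

{\rm(a)} For every compact interval $I\subset(a,a+2\pi)$,
$$
\|q\|_{H^{s-1}(I)}\le C(1+\|U^s\|).
$$
In particular, $\|u\|_s$ is bounded in terms of $\delta_0$ and $\|U^s\|$.

{\rm(b)} Let $M$ be a product of $\nu\ge2$ factors $\partial^ru_j$, each of weight at most $s$, with total weight $\omega$. Then
$$
\int_0^{2\pi}|M|\,d\theta\le C(1+\|U^{s+1}\|)^{(\omega-1-\nu/2)/s}.
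$$
The constants depend only on $n,s,\delta_0$, and on $I-a$ in {\rm(a)} and $\omega$ in {\rm(b)}.
\end{lemma}

\begin{proof}
Give $\partial^rq_i$ the weight $r+1$. For $0\le r<m$ and $\nu\ge2$, the Gagliardo--Nirenberg inequality on $I$ reads
$$
\|f^{(r)}\|_{L^\nu(I)}\le C\|f\|_{L^2(I)}^{1-\gamma}\|f\|_{H^m(I)}^\gamma,\qquad\gamma=\frac{r+1/2-1/\nu}m .
$$
By \eqref{loc}, $\|q\|_{L^2(I)}\le C$. Let $M'$ be a product of $\nu\ge2$ factors $\partial^rq_i$ with $r<m$, of total weight $\omega$. H\"older's inequality then gives
\begin{equation}\label{GN}
\int_I|M'|\,d\theta\le C(1+\|q\|_{H^m(I)})^{(\omega-1-\nu/2)/m}.
\end{equation}

By \eqref{fact}, $u_j$ is a homogeneous polynomial of weight $j$ in $q$ and its derivatives. Separating the linear part, we have
$$
\partial^{s-j}u_j=-\sum_{i=1}^n\binom{n-i}{j-1}q_i^{(s-1)}+R_j,\qquad1\le j\le n .
$$
Here $u_1=0$, and $R_j$ is a sum of products of weight $s$ with at least two factors. The matrix $\big(\binom{n-i}{j-1}\big)$ is the Pascal matrix with the order of $i$ reversed, so it is invertible. Applying \eqref{GN} to $R_j^2$ with $m=s-1$, we get
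$$
\|q\|^2_{H^{s-1}(I)}\le C\|U^s\|^2+C(1+\|q\|_{H^{s-1}(I)})^{\frac{2s-3}{s-1}} .
$$
The last exponent is less than $2$, which proves the inequality in (a). The circle is covered by the intervals $I=a+[\frac\pi2,\frac{3\pi}2]$ with $a=0,\pi$, so the bound for $\|u\|_s$ follows.

On each of these two intervals, the product $M$ in (b) is a sum of products $M'$ of weight $\omega$. Each $M'$ has at least $\nu$ factors, and each factor has at most $s-1$ derivatives. Now (b) follows from \eqref{GN} with $m=s$, and from (a) with $s+1$ in place of $s$.
\end{proof}

\section{Higher Order Derivatives}

We first show that the estimates of the last section apply at all times. The next lemma reflects the known fact that convexity is an open and closed condition on nondegenerate closed curves. We include a proof.

\begin{lemma}\label{convex}
A smooth nondegenerate solution of \eqref{flow} which is convex at one time is convex at all times.
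\end{lemma}

\begin{proof}
Let $\tau_i\to\tau_*$. Suppose first that no $L(\tau_i)$ is convex. Choose solutions of $L(\tau_i)f=0$ that have Cauchy data of norm one at $\theta=0$ and at least $n$ zeros in a period. A subsequence converges smoothly to a nontrivial solution of $L(\tau_*)f=0$. By Rolle's theorem the limit has at least $n$ zeros in a period, counted with multiplicity. So the set of convex times is open.

Suppose next that every $L(\tau_i)$ is convex. By Lemma \ref{interp}(a), the factorizations \eqref{fact} subconverge smoothly on compact subsets of $(a,a+2\pi)$. Hence $L(\tau_*)$ factorizes on this interval, for every $a$. Since $\partial-q_i=e^{\int q_i}\,\partial\, e^{-\int q_i}$, Rolle's theorem shows that a nontrivial solution of $L(\tau_*)f=0$ has at most $n-1$ zeros in $(a,a+2\pi)$. Choosing $a$ with $f(a)\neq0$, we see that $L(\tau_*)$ is convex. So the set of convex times is closed.
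\end{proof}

\begin{proposition}\label{bounds}
Let $u$ be the normalized flow of a convex curve, starting at $\tau=0$ with $\delta(0)\le\delta_0$. Then $u$ exists for all $\tau\ge0$, and $\|u(\tau)\|_s$ is bounded for every $s$. For $\tau\ge1$ the bound depends only on $n$, $s$ and $\delta_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{convex}, \eqref{mono} and Proposition \ref{prop1}, we have $0\le\delta\le\delta_0$ as long as the solution exists. In particular $\bar u_2$ is bounded.

Let $s\ge n$. Differentiating the $j$-th equation of \eqref{N} $s-j$ times, we obtain
$$
U^s_\tau=AU^s_{\theta\theta}-hU^s_\theta-sbU^s+E .
$$
Each entry of $E$ is a linear combination of products of two factors $\partial^ru_i$, with total weight $s+2$. Every factor has weight at least $2$, hence at most $s$.

Let $Q=\int\langle SU^s,U^s\rangle d\theta$. Using \eqref{S} and $h'=b$, we find
$$
\frac{dQ}{d\tau}=-2\|U^{s+1}\|^2+(1-2s)\int b\langle SU^s,U^s\rangle d\theta+2\int\langle SU^s,E\rangle d\theta .
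$$
Since $b=-cu_2+c\bar u_2$, the last two terms consist of a multiple of $\bar u_2Q$ and integrals of products with $\nu=3$ and $\omega=2s+2$. By Lemma \ref{interp}(b), these integrals are bounded by $C(1+\|U^{s+1}\|)^{2-\frac1{2s}}$. The same lemma, with $\nu=2$ and $\omega=2s$, gives
$$
Q\le C(1+\|U^{s+1}\|)^{2-\frac2s}.
$$
By Young's inequality,
$$
\frac{dQ}{d\tau}\le-\|U^{s+1}\|^2+C\le-C_1^{-1}Q^{\frac s{s-1}}+C_1,
$$
where $C_1$ depends only on $n,s,\delta_0$. Thus $Q$ is bounded. Since $\frac s{s-1}>1$, the bound for $\tau\ge1$ does not depend on $Q(0)$. The assertions now follow from Lemma \ref{interp}(a) and Proposition \ref{short}.
\end{proof}

\section{Steady States and the Proof of Theorem \ref{thm3}}

The monotonicity formula \eqref{mono} involves only the first curvature. Nevertheless it determines the limit.

\begin{proposition}\label{limit}
Let $u$ be a convex solution of \eqref{N} on a half line, with every norm $\|u\|_s$ bounded. Then $u\to u^0$ smoothly at the infinite end of the half line.
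\end{proposition}

\begin{proof}
Let $\tau_i$ tend to the infinite end. After passing to a subsequence, $u(\cdot,\tau_i+\cdot)$ converges smoothly on compact sets to a solution $\tilde u$ of \eqref{N} defined for all $\tau$. Since $\delta$ is monotone and bounded, it is a nonnegative constant along $\tilde u$. By \eqref{mono}, $\tilde u_2$ is constant in $\theta$ and $\tau$, so $b=h=0$ for this solution. The system reduces to
$$
\partial_\tau\tilde u_j=\tilde u_j''+2\tilde u_{j+1}' .
$$
If $\tilde u_j$ is constant and $j<n$, this gives $\tilde u_{j+1}'=0$. Integrating the next equation in $\theta$ shows that $\tilde u_{j+1}$ is also independent of $\tau$. By induction, the limit operator $\tilde L$ has constant coefficients.

By continuous dependence, all solutions of $\tilde Lf=0$ satisfy $f(\theta+2\pi)=\varepsilon f(\theta)$. So the characteristic roots of $\tilde L$ are $n$ distinct numbers $i\mu$ with $\mu\in\frac{n-1}2+{\bf Z}$. Their sum is zero, so
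$$
\frac12\sum\mu^2=\tilde u_2\le u_2^0=\frac12\sum_{\lambda\in\Lambda}\lambda^2 .
$$
The set $\Lambda$ is the only $n$-element subset of $\frac{n-1}2+{\bf Z}$ that minimizes the sum of squares. Hence $\tilde L=L_0$. As the sequence $\tau_i$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{ell} and \eqref{mono}, $\ell^2$ is a concave function of $t$. If $\bar u_2$ were negative at some time, then $\ell^2$ would reach zero at a finite earlier time. Hence $0\le\bar u_2\le u_2^0$, that is, $0\le\delta\le u_2^0$.

By \eqref{ell} again, $\ell^2\le C(1+|t|)$, so $\tau\to-\infty$ as $t\to-\infty$. Apply Proposition \ref{bounds} from arbitrary starting times, with $\delta_0=u_2^0$. It shows that all norms of $u$ are bounded. By Proposition \ref{limit}, $\delta\to0$ as $\tau\to-\infty$. Since $\delta$ is nonnegative and nonincreasing, it vanishes identically. The equality case of Proposition \ref{prop1} gives $L=L_0$.

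It follows that $h=0$, so $\theta=\vartheta(p)$ does not depend on time. Also ${\bf y}=G(\tau)\Gamma(\theta)$, and $G_\tau=-GD$ by \eqref{y}. Finally,
\begin{equation}\label{rate}
2cu_2^0=\frac{n+1}3 .
\end{equation}
By \eqref{ell}, $\ell^2$ is therefore a constant multiple of $e^{-(n+1)\tau/3}$, and it equals $\frac{n+1}3(T-t)$ for some $T$. This gives the stated formula.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Let $u$ be the normalized flow of a convex curve. By Propositions \ref{bounds} and \ref{limit}, $v=u-u^0$ tends to zero smoothly as $\tau\to\infty$. We shall show that it decays exponentially. The linearized equation has neutral and unstable modes, so we must use the fact that the curve is closed.

We have $v_\tau=\mathcal Av+N(v)$, where $\mathcal A$ is the linearization of \eqref{N} at $u^0$. We encode the Fourier coefficients of $v$ at frequency $\xi\in{\bf Z}$ in the polynomial
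$$
\hat v_\xi(z)=\sum_{j=2}^n\hat v_j(\xi)z^{n-j}.
$$
Write $L_0(z)=\prod_{\lambda\in\Lambda}(z-i\lambda)$ and $\zeta=i\xi$. Linearizing $L_\tau=[B,L]-nbL$, we find that $\mathcal A$ vanishes at frequency zero. At frequency $\xi\ne0$ it acts on a polynomial $f=f_2z^{n-2}+\dots+f_n$ by
\begin{equation}\label{lin}
\begin{aligned}
\mathcal A_\xi f&=(2\zeta z+\zeta^2)f-cf_2R_\xi,\\
\zeta R_\xi(z)&=zL_0(z+\zeta)-(z+n\zeta)L_0(z).
\end{aligned}
\end{equation}

Let $\Lambda_\xi=\{\lambda\in\Lambda:\lambda+\xi\in\Lambda\}$. Let $\mathcal T_\xi$ be the space of polynomials of degree at most $n-2$ that vanish at $i\lambda$ for all $\lambda\in\Lambda_\xi$. Note that $\mathcal T_0=\{0\}$, and that $\Lambda_\xi$ is empty for $|\xi|\ge n$. Since $R_\xi(i\lambda)=0$ for $\lambda\in\Lambda_\xi$, the space $\mathcal T_\xi$ is invariant under $\mathcal A_\xi$.

\begin{lemma}\label{closed}
For $\lambda\in\Lambda_\xi$ we have $|\hat v_\xi(i\lambda)|\le C\|v\|_{L^\infty}^2$.
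\end{lemma}

\begin{proof}
Let $f$ solve $Lf=0$ with the same Cauchy data at $\theta=0$ as $e^{i\lambda\theta}$. Then $f-e^{i\lambda\theta}=O(\|v\|_{L^\infty})$ in $C^{n-1}[0,2\pi]$. Put $\mu=\lambda+\xi$. The function $e^{-i\mu\theta}f$ is periodic and $L_0(i\mu)=0$, so $\int_0^{2\pi}e^{-i\mu\theta}L_0f\,d\theta=0$. Therefore
$$
0=\int_0^{2\pi}e^{-i\mu\theta}(L-L_0)f\,d\theta=2\pi\hat v_\xi(i\lambda)+O(\|v\|_{L^\infty}^2).\qedhere
$$
\end{proof}

\begin{lemma}\label{spec}
For $\xi\ne0$, every eigenvalue of $\mathcal A_\xi$ on $\mathcal T_\xi$ has negative real part.
\end{lemma}

\begin{proof}
By complex conjugation we may assume $\xi>0$. Write the eigenvalue as $-2\xi\eta$, and let $f$ be an eigenvector. By \eqref{lin},
$$
2\zeta(z-z_0)f=cf_2R_\xi,\qquad z_0=i(\eta-\xi/2).
$$
Hence $f_2\ne0$, and $z_0$ is a root of $R_\xi/\prod_{\lambda\in\Lambda_\xi}(z-i\lambda)$.

Put $a_\lambda=\lambda+\xi/2$. Since $\Lambda=-\Lambda$, the substitution $z=i(\eta-\xi/2)$ gives
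$$
L_0(z)=i^n\prod_{\lambda\in\Lambda}(\eta-a_\lambda),\qquad L_0(z+\zeta)=i^n\prod_{\lambda\in\Lambda}(\eta+a_\lambda).
$$
The set $\{a_\lambda:\lambda\in\Lambda_\xi\}$ is symmetric about zero, so these factors are common to both products. They are exactly the factors divided out above. For each remaining $\lambda$ we have $\lambda+\xi>\frac{n-1}2$ and $\lambda\ge-\frac{n-1}2$, so $a_\lambda>0$. Denote these remaining numbers by $\alpha_1,\dots,\alpha_m$. Their sum is $\sum_{\lambda\in\Lambda}a_\lambda=n\xi/2$, and
$$
\Big(\eta-\frac\xi2\Big)\prod_{r=1}^m(\eta+\alpha_r)=\Big(\eta-\frac\xi2+n\xi\Big)\prod_{r=1}^m(\eta-\alpha_r).
$$

Suppose that $\beta=-{\rm Re}\,\eta\ge0$. Put $Z_r=\frac{\eta+\alpha_r}{\eta-\alpha_r}$ and $Z=Z_1\cdots Z_m$. Then
\begin{equation}\label{Z}
Z=1+\frac{n\xi}{\eta-\xi/2},\qquad 1-|Z_r|^2=\frac\beta{\alpha_r}|1-Z_r|^2 .
\end{equation}
We now use Julia's inequality for a finite Blaschke product, which is obtained as follows. We have
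$$
1-Z=\sum_rZ_1\cdots Z_{r-1}(1-Z_r),\qquad1-|Z|^2=\sum_r|Z_1\cdots Z_{r-1}|^2(1-|Z_r|^2).
$$
The Cauchy--Schwarz inequality and the second identity in \eqref{Z} give
$$
\beta|1-Z|^2\le\Big(\sum_r\alpha_r\Big)(1-|Z|^2)=\frac{n\xi}2(1-|Z|^2).
$$
Insert the first identity in \eqref{Z} and multiply by $|\eta-\xi/2|^2$. The result is
$$
n^2\xi^2\beta\le n^2\xi^2\beta-\tfrac12n^2(n-1)\xi^3,
$$
a contradiction.
\end{proof}

\begin{proposition}\label{exp}
For every $s$, $\|v(\tau)\|_s$ decays exponentially as $\tau\to\infty$.
\end{proposition}

\begin{proof}
Fix $s\ge n+1$. In the complexification of ${\bf H}_s$, let $\mathcal T$ be the subspace of functions whose Fourier polynomials lie in $\mathcal T_\xi$ for all $\xi$. In the variables $V_j=\zeta^{-j}f_j$ we have $\mathcal A_\xi=-\xi^2(A+O(\xi^{-2}))$. We use \eqref{S} for large $|\xi|$, and Lemma \ref{spec} for the finitely many other frequencies. This gives $\gamma>0$ such that $e^{\tau\mathcal A}$ has norm at most $Ce^{-\gamma\tau}$ on $\mathcal T$.

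Let $P$ be a projection onto $\mathcal T$ whose kernel involves only the frequencies $|\xi|<n$. By Lemma \ref{closed},
$$
\|(1-P)v\|_s+\|\mathcal A(1-P)v\|_s\le C\|v\|_s^2 .
$$
Since $\|v\|_{s+4}$ is bounded, interpolation gives $\|N(v)\|_s\le C\|v\|_{s+1}^2\le C\|v\|_s^{3/2}$.

Let $m(\tau)=\sup_{\tau'\ge\tau}\|v(\tau')\|_s$, which tends to zero. Duhamel's formula for
$$
(Pv)_\tau=\mathcal APv+P\mathcal A(1-P)v+PN(v)
$$
yields
$$
m(\tau+\tau_1)\le Ce^{-\gamma\tau_1}m(\tau)+Cm(\tau)^{3/2}\qquad(\tau_1>0).
$$
For a large fixed $\tau_1$ and all large $\tau$, the right side is at most $m(\tau)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{ell}, \eqref{rate} and Proposition \ref{exp}, $\ell^2e^{(n+1)\tau/3}$ has a positive limit. Hence $T=\int_0^\infty\ell^2d\tau$ is finite, and for some $K>0$,
\begin{equation}\label{T}
T-t=(K+o(1))e^{-(n+1)\tau/3}.
\end{equation}
Since $\ell\to0$, the interval $[0,T)$ is maximal. The vector field $h$ decays exponentially with all its derivatives. So $\theta(p,\tau)$ converges smoothly to a diffeomorphism $\vartheta(p)$.

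Let ${\bf z}(\cdot,\tau)$ solve $L{\bf z}=0$ with ${\bf z}^{(r)}(0)=\Gamma^{(r)}(0)$ for $0\le r<n$. Then ${\bf z}\to\Gamma$ exponentially in each $C^r$ norm, and ${\bf y}=G(\tau){\bf z}$ for an invertible matrix $G(\tau)$. Differentiating \eqref{y} $r$ times at $\theta=0$, we obtain
$$
G_\tau\Gamma^{(r)}(0)=G\,(B{\bf z})^{(r)}(0),\qquad0\le r<n .
$$
The vectors $\Gamma^{(r)}(0)$ form a basis, and $\Gamma''=-D\Gamma$. Thus $G_\tau=G(-D+\mathcal R(\tau))$, where $\mathcal R$ decays exponentially.

We apply Levinson's theorem \cite[Theorem 1.3.1]{Ea} in the following form. If $D$ is a constant real diagonal matrix and $\mathcal R$ is integrable on $[0,\infty)$, then the system $Y_\tau=(-D+\mathcal R^T)Y$ has a fundamental matrix $(I+o(1))e^{-\tau D}$. Since $G^T$ is also a fundamental matrix, $G=G_1e^{-\tau D}(I+o(1))$ with $G_1$ constant and invertible. Therefore
$$
e^{\tau D}G_1^{-1}{\bf y}=(I+o(1)){\bf z}\to\Gamma\quad\mbox{in }C^\infty .
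$$
By \eqref{T}, the theorem holds with $G_0=K^{\frac3{n+1}D}G_1^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $n=2k+1$. The curve $(1,{\bf X}_0)$ is convex, so Theorem \ref{thm2} applies to it. The first component of the solution satisfies the linear heat equation $f_t=f_{\sigma\sigma}$ with initial value $1$, so it remains equal to $1$. Thus the solution is $(1,{\bf X})$, and ${\bf X}$ is the unique solution of \eqref{aff}.

The components of $G_0(1,{\bf X})$ are affine functions of ${\bf X}$. Let $\Phi_j$ be the complex valued function formed by the two components of frequency $j$. Theorem \ref{thm2} gives the stated asymptotics.

It remains to see that $\Phi$ is invertible. Let ${\bf e}$ be the coordinate vector of frequency zero. Then $G_0(1,{\bf X})\to{\bf e}$, so ${\bf e}=G_0(1,{\bf X}_*)$ for some point ${\bf X}_*$. If the linear part of $\Phi$ annihilates a vector ${\bf Y}$, then $G_0(0,{\bf Y})$ is a multiple of ${\bf e}$. Hence $(0,{\bf Y})$ is a multiple of $(1,{\bf X}_*)$, and ${\bf Y}=0$.
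\end{proof}

\begin{remark}
The case $n=3$ of Theorem \ref{thm2} gives a projectively invariant evolution of plane ovals. Hildebrand \cite{Hi} showed that a smooth oval without inflection points in ${\bf RP}^2$, other than a conic, has a projectively invariant periodic parametrization, unique up to a shift. Lift the oval to ${\bf R}^3$ so that this parameter is the arc-length, and apply \eqref{flow}. The resulting ovals depend equivariantly on the initial one. They are nested, because a linear function that is positive on the curve stays positive by the maximum principle. They shrink to a point, and their limiting shape is a conic. We do not claim that Hildebrand's parametrization is preserved by the flow.
\end{remark}

\begin{remark}
Our results require smooth initial curves that are convex in the strict sense of Section 1. For other nondegenerate curves we have proved only short time existence. We do not know whether the affine flow in ${\bf R}^{2k}$, $k\ge2$, can be started from an arbitrary limit of convex curves, such as a polygon.
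\end{remark}

\end{document}
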